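\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Ramification of the Galois closure in polynomial time]{Ramification filtration of the
Galois closure and construction of non-abelian extensions of local fields in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Local field, Eisenstein polynomial, ramification filtration, hidden slopes, Galois
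group, Artin--Schreier theory, polynomial time}
\subjclass[2020]{11S15, 11S20, 11Y40}

\begin{abstract}
Let $f$ be a separable polynomial over a local field with finite residue field of characteristic
$p$. We prove that the ramification filtration of the Galois group of $f$ can be computed
deterministically, in time polynomial in $p$ and in the size of $f$. The output consists of the
exact breaks and of permutations generating every ramification group. The splitting field, whose
degree can be exponential, is never built.

The main tool is an explicit system of generators of the absolute Galois group of $\F_q((t))$. One
can pass in polynomial time from a polynomial to the action of the generators on its roots, and
from an arbitrary finite action back to a polynomial.
\end{abstract}

\maketitle

\section{Introduction}

The ramification polygon of an Eisenstein polynomial gives the breaks of the extension generated
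by one root, and the normal form of Monge \cite{Mon11} is built on these breaks. The splitting
field usually has many more, which are called \emph{hidden slopes} in \cite{GJK25}. They are needed
for Artin conductors and for the discriminant of a Galois closure, and the tables of local fields
\cite{JR06,GJK25} record them together with the Galois group. They have been obtained by factoring
resolvents or by searching for global models \cite{Car23}. The difficulty is that the degree of the
splitting field, and the denominators of its breaks, can be exponential in the degree of the
polynomial.

In this paper we show that the whole filtered Galois group can be computed in deterministic
polynomial time, for every separable polynomial over every non-archimedean local field (Theorem
\ref{th:main}). The running time is allowed to be polynomial in the residue characteristic, which
is at most the degree as soon as there is wild ramification.

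Earlier algorithms concern the group without its filtration, whose complexity is the subject of
Lenstra's Problem 3.9 in \cite{Len92}. Ramification polygons with one side are treated by Greve and
Pauli \cite{GP12}, and those with two sides by Greve \cite{Gre10}. Milstead \cite{Mil17} and Doris
\cite{Dor20} go further by means of resolvents, without a polynomial bound.

Our method rests on a second result. Monge constructs the equation of a totally ramified abelian
extension from its norm group. Over $K=\F_q((t))$ we construct the equations of all separable
extensions from their Galois-theoretic description (Theorem \ref{th:dict}). More precisely, we
define generators of the absolute Galois group of $K$ for which the correspondence between
polynomials and tuples of permutations is computable in polynomial time \emph{in both directions}.
The abstract structure of this group is due to Koch \cite{Koc67}. Explicit generators, with a
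description of the ramification groups, were found by Abrashkin for $p$-extensions of nilpotency
class less than $p$, starting from \cite{Abr95}.

The generators are obtained as follows. A $p$-extension of $K$ extends to a cover of the affine
line \cite{Har80,Kat86}. We extend it further to the plane, and require a family of Frobenius
classes at infinity to be trivial. This keeps the Galois group unchanged and makes the cover cyclic
along the second axis, where an element of the group can be read off. The family is infinite, but
all except polynomially many of its conditions hold automatically.

To separate two very close breaks we use wild base changes with a single break, a device that also
appears in \cite{Abr95}. Each base change stretches the ramification above its break. Iterating
would produce equations of exponential size, so after each step we pass to permutations, set aside
the generators of large index, and construct a new small equation. The $p$-adic case follows from
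Deligne's theory of close fields \cite{Del84}.

\subsection{Notation}
A local field $K$ has ring of integers $\cO_K$, normalized valuation $v_K$, absolute Galois group
$G_K$, and residue field $k$ with $q$ elements and characteristic $p$. The trace from a finite
field to $\F_p$ is written $\Tr$. Ramification groups in the upper numbering are written $G^v$, and
for a finite quotient $G$ of $G_K$ we put $G^{v+}=G^{v+\varepsilon}$ with $\varepsilon>0$ small.
Breaks are upper breaks unless stated otherwise. For a finite separable extension $L/K$ the
positive breaks are the points where the Herbrand function $\psi_{L/K}$ changes slope. They are
also the points where the orbits of $G_K^v$ on the embeddings of $L$ change, and
$G_K^v\cap G_L=G_L^{\psi_{L/K}(v)}$; see the appendix of \cite{Del84}.

The input is a monic separable $f\in\cO_K[X]$ of degree $n$, known modulo a power of the maximal
ideal with exponent larger than $2v_K(\disc f)$. Its \emph{size} is measured by $n$, by
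$v_K(\disc f)$ and, in characteristic $0$, by $v_K(p)$. \emph{Polynomial time} always means
deterministic time polynomial in $p$, $\log q$ and the size of the data. Within this bound we can
construct finite fields and normal bases and factor over them \cite[\S2.8]{Len92}. We can factor
over local fields and present each factor by an unramified extension and an Eisenstein polynomial
\cite{Chi91,CG00,Pau01}. In permutation groups we can find orders, normal closures and pointwise
stabilizers \cite{Ser03}. We also use the following bound \cite[after Problem 3.11]{Len92}:
\begin{equation}\label{eq:tame}
\parbox{0.8\textwidth}{if $f$ is irreducible, the maximal tame subextension of its splitting field
has degree at most $n^4$.}
\end{equation}
Until \S\ref{sec:padic} all fields have characteristic $p$.

\section{Unipotent equations and their reduction}

Let $U$ be a group of block upper triangular matrices with $h$ identity blocks on the diagonal, the
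entries above them being arbitrary. We call $h$ the \emph{length} of $U$. The \emph{depth} of an
entry is the index of its block column minus that of its block row. Let $U^d$ be the normal
subgroup where the entries of depth $1,\dots,d-1$ vanish. Then $U^1=U$, $U^h=1$, and $U^d$ is
central modulo $U^{d+1}$. Every finite $p$-group embeds in some $U(\F_p)$. We write $F$ for the
$p$-th power map, applied to matrices entry by entry.

Let $R$ be a connected $\F_p$-algebra and $A\in U(R)$. The equation
\[ Y=A\,F(Y) \]
is a tower of Artin--Schreier equations, whose solutions form a right $U(\F_p)$-torsor. A solution
defines a representation $\rho_A(\gamma)=Y^{-1}\gamma(Y)$ of the \'etale fundamental group
$\pi_1(R)$. The \emph{equivalent} matrices $g^{-1}AF(g)$, for $g\in U(R)$, define the same
representation. For a $2\times2$ matrix with corner $\eta$ we get a character $\chi_\eta$ with
values in $\F_p$, which vanishes exactly when $\eta\in(F-1)R$. We will use three elementary facts.

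\begin{enumerate}
\item[(F1)] Adding $\eta$ to an entry of $A$ of depth $d$ adds $\chi_\eta$ to that entry of
$\rho_A$, and does not change its other entries of depth $\le d$.
\item[(F2)] If $R=\F_{p^a}$ and $\Fr$ is the geometric Frobenius, then $Y\rho_A(\Fr)Y^{-1}$ equals
$N(A)=AF(A)\cdots F^{a-1}(A)$. In particular $\chi_\eta(\Fr)=\Tr\eta$. Moreover $A$ becomes
equivalent to $1$ over the extension of degree $p^s$ if $p^s\ge h$.
\item[(F3)] Every representation $\rho:\pi_1(R)\to U(\F_p)$ is some $\rho_A$. Indeed, if $\theta$
has trace $1$ in the Galois cover cut out by $\rho$, take
$Y=\sum_\gamma\gamma(\theta)\rho(\gamma)^{-1}$ and $A=YF(Y)^{-1}$.
\end{enumerate}

\begin{definition}
Let $w$ be a positive integer. A matrix in $U(k((t)))$ has \emph{weight} $w$ if its entries of
depth $d$ have valuation $\ge-dw$ for all $d$. A matrix over a polynomial ring has weight $w$ if
its entries of depth $d$ have total degree $\le dw$.
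\end{definition}

The matrices of weight $w$ form a group. In the rest of this section $K=k((t))$.

\begin{lemma}\label{lem:red}
Every $A\in U(K)$ of weight $w$ is equivalent to a matrix $A^\flat\in U(k[t^{-1}])$ of weight $w$.
This matrix, and the equivalence to any given precision, are computable in polynomial time. If for
each $i$ the entries of depth $i$ of $A-A'$ have valuation $\ge m-iw$, where $A'$ also has weight
$w$, then $A^\flat\equiv A'^\flat$ modulo $U^{d+1}$ whenever $dw<m$.
\end{lemma}

\begin{proof}
Go through the entries by increasing depth. Let $a\in tk[[t]]$ be the part of the current entry
with positive exponents, and put $y=a+a^p+a^{p^2}+\cdots$. Replace $A$ by $g^{-1}AF(g)$, where $g$
is the elementary matrix with $y$ in the current position. This removes $a$, preserves the weight,
and otherwise changes only deeper entries. At a depth $i$ with $iw<m$, the series $y$ for $A$ and
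$A'$ agree modulo $t^{m-iw}$. So the congruence between $A$ and $A'$ persists, and the reduced
entries are equal. This also bounds the precision needed for the computation.
\end{proof}

It follows that $G_K\to\pi_1(k[t^{-1}])$ induces an isomorphism of maximal pro-$p$ quotients
\cite{Har80,Kat86}. It is injective by (F3) and Lemma \ref{lem:red}. It is surjective because
$k[t^{-1}]\cap(F-1)K=(F-1)k[t^{-1}]$. Here, as often below, we use that a proper closed subgroup
of a pro-$p$ group is killed by a non-zero character with values in $\F_p$.

The weight and the largest break control each other, independently of the size of the matrices.

\begin{lemma}\label{lem:weight}
\textup{(a)} If $A\in U(K)$ has weight $w$, then $\rho_A$ has no break beyond $h^2w$.

\textup{(b)} If $\rho:G_K\to U(\F_p)$ has no break beyond an integer $v\ge0$, then $\rho=\rho_A$ for
some $A$ of weight $p(v+1)$.
\end{lemma}

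\begin{proof}
(a) Let $E_d/K$ be the Galois extension generated by the entries of $Y$ of depth $\le d$. By
induction an entry $y$ of depth $d$ satisfies $y-y^p=c$ with $c\in E_{d-1}$ and $v_K(c)\ge-dw$,
whence $v_K(y)\ge-dw/p$. Suppose that $E_{d-1}/K$ has ramification index $e$ and no break beyond
$b\ge0$. For $v>b+dw$ we have $G_K^v=G_{E_{d-1}}^{\psi(v)}$ with $\psi(v)\ge e(v-b)>edw$, so this
group fixes $y$. Now sum over $d$.

(b) The different $\mathfrak D$ of the field cut out by $\rho$ has $v_K(\mathfrak D)<v+1$, and
$\mathfrak D^{-1}$ contains an element of trace $1$. Use this element in (F3).
\end{proof}

\begin{lemma}\label{lem:tri}
Let $L=K[X]/(f)$. In polynomial time we can decide whether the Galois group of $f$ is a $p$-group.
If it is, we can compute to any given precision a basis $b=(b_1,\dots,b_n)$ of $L$ such that
$F(b)=bA$, with $A$ unitriangular over $k[t^{-1}]$ and of polynomially bounded weight.
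\end{lemma}

\begin{proof}
The fixed vectors of $F$ in $L\otimes K^{\rm sep}$ form the permutation module on the roots. So the
group is a $p$-group exactly when $F$ is unitriangular in some basis of $L$, and then every
non-zero quotient of $L$ by an $F$-stable subspace has a non-zero fixed vector.

Put $\Lambda=\cO_K[X]/(f)$. Comparing Vandermonde determinants, $\det F$ on $\Lambda$ has valuation
$\delta=(p-1)v_K(\disc f)/2$. If $t^{-a}x$ is fixed and $x\in\Lambda$ is primitive, then
$F(x)=t^{(p-1)a}x$, so $0\le a\le\delta$. Since $F$ is topologically nilpotent on $t\Lambda$, the
fixed vectors correspond to the kernel of the $\F_p$-linear map
\[ F-1:t^{-\delta}\Lambda/t\Lambda\longrightarrow t^{-p\delta}\Lambda/t\Lambda, \]
the class of $y$ giving the vector $y+\sum_{i\ge0}F^i(Fy-y)$. If there is a non-zero one, pass to
$\Lambda/\cO_Kx$ and repeat. The valuation of $\det F$ does not increase, and each step loses at
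most $p\delta$ digits of precision. If all $n$ steps succeed we have an integral basis $x_i$ such
that $F$ is unitriangular in the basis $t^{-a_i}x_i$, with entries of valuation $\ge-p\delta$.
Conclude by Lemma \ref{lem:red}.
\end{proof}

\section{Extension to the plane and explicit Galois elements}\label{sec:plane}

Let $k$ be any finite field. Let $\Gamma$ be the Galois group of the maximal pro-$p$ \'etale cover
of the line $\operatorname{Spec}k[z]$ in which the origin splits completely. Define $\Gamma_2$ in
the same way for the plane $\operatorname{Spec}k[z,s]$, always taking the origin as base point. A
matrix $A$ with $A(0)=1$ has the distinguished power series solution
\[ Y_A=A\,F(A)\,F^2(A)\cdots, \]
so $\rho_A$ is a well defined homomorphism on $\Gamma$ or $\Gamma_2$, not only a conjugacy class.
All homomorphisms to $U(\F_p)$ are of this form. The $z$-axis and the $s$-axis give two maps
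$i_1,i_2:\Gamma\to\Gamma_2$. A polynomial is \emph{reduced} if none of its monomials is a $p$-th
power, so that in particular it has no constant term. Every character of $\Gamma$ or $\Gamma_2$ is
$\chi_\eta$ for a unique reduced $\eta$.

\subsection{The Frobenius class of an arc}
An \emph{arc of order} $m\ge1$ is a substitution
\[ \alpha=(m,\mathbf a,\mathbf b):\qquad (z,s)\longmapsto\mathbf a\,t^{-1}+\mathbf b\,t^{m-1}, \]
where $\mathbf a,\mathbf b\in k'^2$ for a specified finite extension $k'$ of $k$. The pro-$p$
fundamental groups of $k'((t))$ and $k'[t^{-1}]$ coincide, so the Frobenius of the point $t^{-1}=0$
defines a conjugacy class $\Fr_\alpha$ in $\Gamma_2$. By (F2), $\rho_A(\Fr_\alpha)$ is conjugate in
$U(\bar k)$ to $N(C)$, where $C$ is the constant term of $(A\circ\alpha)^\flat$. In particular
$\chi_\eta(\Fr_\alpha)$ is the trace of the constant term of $\eta\circ\alpha$. If $\eta(0)=0$ and
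$\deg\eta\le m$, this gives
\begin{equation}\label{eq:arc}
\chi_\eta(\Fr_\alpha)=\Tr\bigl(\partial_{\mathbf b}\eta_m(\mathbf a)\bigr),
\end{equation}
where $\eta_m$ is the homogeneous part of degree $m$ and $\partial_{\mathbf b}$ is the derivative
along $\mathbf b$. For a \emph{radial} arc $(m,\mathbf a,c\,\mathbf a)$ the value is
$m\Tr(c\,\eta_m(\mathbf a))$.

\begin{lemma}\label{lem:auto}
Let $A\in U(k[z,s])$ have weight $w$ and $A(0)=1$. If $\alpha$ has order $m>dw$, then
$\rho_A(\Fr_\alpha)\in U^{d+1}$.
\end{lemma}

\begin{proof}
The entries of depth $i$ of $A\circ\alpha-A(\mathbf a t^{-1})$ have valuation $\ge m-iw$. The
matrix $A(\mathbf a t^{-1})$ is unchanged by the reduction and has constant term $1$. Apply Lemma
\ref{lem:red}.
\end{proof}

\subsection{A family of conditions}
Fix $m_0\ge1$ prime to $p$, and $c_0\in k$ with $\Tr c_0=1$. Let $J_m$ be the space of forms of
degree $m$ in $k[z,s]$ that are divisible by $s$. For each $m$ we choose a finite set $\cA_m$ of
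arcs of order $m$ such that
\begin{equation}\label{eq:basis}
\parbox{0.8\textwidth}{the map $J_m\to\F_p^{\cA_m}$ given by \eqref{eq:arc} is surjective, and its
kernel consists of $p$-th powers.}
\end{equation}
All choices are made by a fixed deterministic rule, in time polynomial in $m$.

Suppose that $p\mid m$, and take $\omega$ of degree $m$ over $k$. For $\eta\in J_m$ the equality
$\partial_s\eta(1,\omega)=0$ forces $\partial_s\eta=0$, which means that $\eta$ is a $p$-th power.
Consider the arcs $(m,(1,\omega),(0,c))$ with $c$ in an $\F_p$-basis of $k(\omega)$. We keep a
maximal subset whose functionals on $J_m$ are independent.

Suppose that $p\nmid m$. Let $\Phi(z,s)$ be a form of degree $m-1$ with $\Phi(0,1)=1$: we take
$\Phi=1$ if $m=1$, $\Phi=z+s$ if $m=2$, and $\Phi$ irreducible otherwise. Then $\Phi(1,0)$ and
$\Phi(1,1)$ are non-zero. If $m>1$, let $\Phi(1,\omega)=0$ and put in $\cA_m$ the radial arcs at
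$(1,\omega)$ with $c$ in an $\F_p$-basis of $k(\omega)$. The forms of degree $m$ killed by these
arcs are
\[ \eta=(\beta_1z+\beta_2s)\,\Phi,\qquad\beta_1,\beta_2\in k. \]
If $m\ne m_0$ we add the radial arcs at $(0,1)$ with $c$ in an $\F_p$-basis of $k$, which impose
$\beta_2=0$. If $m=m_0$ we add instead the radial arcs at $(0,1)$ with $c$ in a basis of the
elements of trace zero, and the radial arc at $(1,1)$ with $c=c_0/\Phi(1,1)$. The former impose
$\beta_2\in\F_p$, and then the latter imposes
\begin{equation}\label{eq:tie}
\beta_2=-\Tr(c_0\beta_1).
\end{equation}
In both cases $\beta_1=0$ implies $\eta=0$, and $\#\cA_m=\dim_{\F_p}J_m$. So \eqref{eq:basis}
holds.

Let $\Pi$ be the quotient of $\Gamma_2$ by the closed normal subgroup generated by the
$\Fr_\alpha$ with $\alpha\in\bigcup_m\cA_m$.

\begin{prop}\label{prop:plane}
The map $i_1:\Gamma\to\Pi$ is an isomorphism. Given $A\in U(k[z])$ of weight $w$ with $A(0)=1$, we
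can compute in polynomial time $\tilde A\in U(k[z,s])$ of weight $w$ such that $\tilde A(z,0)=A$
and $\rho_{\tilde A}$ factors through $\Pi$.
\end{prop}

\begin{proof}
Let $\chi_\eta$ be a non-zero character of $\Pi$, with $\eta$ reduced of degree $m$. The form
$\eta_m$ is killed by $\cA_m$ and is not a $p$-th power, so it is not in $J_m$. Therefore
\begin{equation}\label{eq:deg}
\deg\eta(z,0)=\deg\eta .
\end{equation}
Thus $\chi_\eta\circ i_1\neq0$, and $i_1$ is surjective. Injectivity will follow from the second
assertion.

Start from $\tilde A=A$. Assume that $\tilde A$ has weight $w$ and that all the classes
$\rho_{\tilde A}(\Fr_\alpha)$, for $\alpha\in\bigcup_m\cA_m$, lie in $U^d$. Their entries of depth
$d$ are then invariant under conjugation, and we compute them for the arcs of order $\le dw$. For
each position of depth $d$ there is an $\eta\in J_1\oplus\dots\oplus J_{dw}$ such that the values
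$\chi_\eta(\Fr_\alpha)$ cancel these entries. It is found from \eqref{eq:basis} by descending
degree, since by \eqref{eq:arc} a form has no effect on arcs of larger order. We add $\eta$ to
$\tilde A$ in that position. Now all the classes lie in $U^{d+1}$: those of order $\le dw$ by
(F1), and the others by Lemma \ref{lem:auto}, because the weight is still $w$. After $h-1$ steps we
are done.
\end{proof}

\subsection{Reading an element on the second axis}
Let $C\subset\Pi$ be the image of $i_2$. A non-zero character of $C$ is given by a reduced
$\eta\in k[s]$ which is killed by the chosen arcs at $(0,1)$. Hence $\eta$ has degree $m_0$ and
leading coefficient in $\F_p$. The characters of $C$ thus form a space of dimension at most one, so
$C$ is procyclic. It is generated by the Frobenius of the radial arc $(m_0,(0,1),(0,c_0))$, on which
no non-zero character vanishes.

We define $\sigma_{m_0,c_0}\in\Gamma$ by
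\[ i_1(\sigma_{m_0,c_0})=\prod_x\Fr_x\in C, \]
where $x$ runs over the closed points of the $s$-axis with $s^{m_0}=c_0$. We now let $(m_0,c_0)$
vary, each pair having its own quotient $\Pi$.

\begin{prop}\label{prop:sigma}
Let $A\in U(k[z])$ have weight $w$ and $A(0)=1$.
\begin{enumerate}
\item[(a)] If $m>dw$, then $\rho_A(\sigma_{m,c})\in U^{d+1}$.
\item[(b)] The matrix $\rho_A(\sigma_{m,c})$ is computable in polynomial time.
\item[(c)] The element $\sigma_{m,c}$ is killed by the $\chi_a$ with $\deg a<m$. When $c$ runs over
an $\F_p$-basis of $k$ consisting of elements of trace $1$, the functionals
$a\mapsto\chi_a(\sigma_{m,c})$ form a basis of the dual of $kz^m$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Apply Lemma \ref{lem:auto} to $\tilde A$ and to the arc whose Frobenius generates $C$.

(b) Put $B=\tilde A(0,s)$ and $Y=Y_B$. We have to compute $g=\rho_B(\Fr_x)$. The image of $\rho_B$
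is abelian, so $Z=YgY^{-1}$ is Galois invariant and lies in $U(k[s])$. It has weight $w$, by the
bound on $Y$ in the proof of Lemma \ref{lem:weight}. By (F2) it satisfies
\[ ZB=B\,F(Z),\qquad Z(x)=N(B(x)). \]
This is a linear system over $\F_p$ in the coefficients of $Z$. Its solution is unique, because the
first equation says that $Y^{-1}ZY$ is fixed by $F$, hence constant. We solve the system and obtain
$g=Z(0)$.

(c) The first assertion is (a) for $2\times2$ matrices. Let $\chi_\eta$ be the character of $\Pi$
with $\eta$ reduced and $\eta(z,0)=a_mz^m\ne0$. By \eqref{eq:deg} it has degree $m$. By
\eqref{eq:tie} the coefficient of $s^m$ in $\eta$ is $\beta_2=-\Tr(c\,a_m/\Phi(1,0))$. The power
sums of the roots of $s^m-c$ vanish in degrees $1,\dots,m-1$, so
\[ \chi_\eta\Bigl(\prod_x\Fr_x\Bigr)=\Tr(m\beta_2c)=-m\Tr\bigl(c\,a_m/\Phi(1,0)\bigr).\qedhere \]
\end{proof}

\section{Generators of the absolute Galois group and construction of extensions}

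Let $K=k((t))$ and $u=t^{-1}$. The tame part of the splitting field of a reducible polynomial may
be too large to write down. We therefore need Galois elements which can be evaluated on each factor
separately, using only the tame field that belongs to that factor.

\subsection{Tame levels}
Let $k_r/k$ be the extension of degree $r$. We construct it as the tensor product of extensions of
prime power degree, taken from one fixed tower for each prime. We fix generators $\theta_r$ of
normal bases of $k_r/k$, with $\theta_1=1$, which are compatible under the traces. Along a tower
this is done by multiplying any normal element by a suitable unit of the group algebra, since units
lift along the maps of group algebras. For general $r$ one takes products. We also fix compatible
roots $u^{1/e}$ and primitive roots of unity $\zeta_e$ for $p\nmid e$, one prime power at a time.
All these data are computable in time polynomial in $r$ and $e$.

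A \emph{level} is a pair $\lambda=(e,r)$ with $e\mid q^r-1$. Levels are ordered by divisibility,
and two levels $\lambda,\mu$ have a greatest lower bound $\lambda\wedge\mu$, given by the gcd's.
Put $R_\lambda=k_r[u^{1/e}]$ and $K_\lambda=k_r((u^{-1/e}))$. The group
$T_\lambda=\Gal(K_\lambda/K)$ consists of the elements $\tau^a\varphi^b$ with
$(a,b)\in\Z/e\times\Z/r$. Here $\tau$ multiplies $u^{1/e}$ by $\zeta_e$, and $\varphi$ raises the
coefficients to the $q$-th power.

Let $\Gamma_\lambda$ be the group $\Gamma$ of Section \ref{sec:plane} for the field $k_r$ and the
variable $z=u^{1/e}$. It is the Galois group over $k_r(z)$ of the field
$\Omega_\lambda\subset k_r((z))$ generated by the entries of all the $Y_A$. The action of
$T_\lambda$ on power series in $z$ preserves $\Omega_\lambda$. Thus
$\Gal(\Omega_\lambda/k(u))=\Gamma_\lambda\rtimes T_\lambda$, and
\begin{equation}\label{eq:conj}
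\rho_A(\delta\gamma\delta^{-1})=\rho_{\delta^{-1}A}(\gamma)\qquad
(\delta\in T_\lambda,\ \gamma\in\Gamma_\lambda).
\end{equation}
As $G_{K_\lambda}$ maps onto $\Gamma_\lambda$, the algebra $K\otimes_{k(u)}\Omega_\lambda$ is a
field. By (F3), Lemma \ref{lem:red} and (F2), the union of these fields is $K^{\rm sep}$. Hence
\[ G_K=\Gamma_\infty\rtimes T,\qquad\Gamma_\infty=\varprojlim\Gamma_\lambda,\quad
T=\varprojlim T_\lambda, \]
and $\Gamma_\infty$ is the wild inertia group. We write $\pi_\mu$ for the projections to
$\Gamma_\mu$.

\subsection{Bases at a fixed level}
To compare levels we measure degrees in $u$. A matrix $A\in U(R_\lambda)$ with $A(0)=1$ is
\emph{$w$-bounded}, for an integer $w\ge1$, if its entries of depth $d$ have degree $\le pdw$ in
$u$. Let $H_\lambda(j)$ be the space of characters $\chi_a$ of $\Gamma_\lambda$ with
$\deg_ua\le pj$.

\begin{definition}
An element $\gamma\in\Gamma_\lambda$ is \emph{$j$-small} if $\rho_A(\gamma)\in U^{d+1}$ for every
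$U$, every $w$-bounded $A$ and every $d$ with $dw\le j$. A \emph{good basis} is a family
$(B_j)_{j\ge0}$ in which $B_j$ consists of $j$-small elements that give a basis of the dual of
$H_\lambda(j+1)/H_\lambda(j)$. It is \emph{effective} if every $\rho_A$ can be evaluated on it in
polynomial time.
\end{definition}

The $j$-small elements kill $H_\lambda(j)$. They form a subgroup stable under $T_\lambda$, and their
projections to lower levels are $j$-small. By Proposition \ref{prop:sigma}, the $\sigma_{m,c}$ with
$epj<m\le ep(j+1)$ form the part $B_j$ of an effective good basis.

\begin{lemma}\label{lem:free}
Let $(B_j)$ be a good basis, and assign an element $g_\gamma\in U(\F_p)$ to each of its members
$\gamma$. There is a $w$-bounded $A$ with $\rho_A(\gamma)=g_\gamma$ for all $\gamma$ if and only if
$g_\gamma\in U^{d+1}$ whenever $\gamma\in B_j$ and $dw\le j$. If the basis is effective, $A$ can be
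found in polynomial time. In particular $\Gamma_\lambda$ is the free pro-$p$ group on any good
basis.
\end{lemma}

\begin{proof}
The condition is necessary by definition. Assume it, and suppose that a $w$-bounded $A$ gives the
right values modulo $U^d$. For $j\ge dw$ the values on $B_j$ are also right modulo $U^{d+1}$, both
sides being trivial. The sets $B_j$ with $j<dw$ give a basis of the dual of $H_\lambda(dw)$. So by
(F1) the remaining errors are removed by adding polynomials of degree $\le pdw$ without constant
term to the entries of depth $d$. These are found by linear algebra, and we conclude by induction
on $d$.

A good basis converges to $1$, and it generates $\Gamma_\lambda$ because no non-zero character kills
it. Taking $w$ large, we see that every finitely supported assignment extends to a homomorphism.
\end{proof}

We next make a basis which is permuted by $T_\lambda$. An \emph{index} is a triple $\iota=(j,i,c)$
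with $j\ge0$, $1\le i<p$, and $c$ in a fixed $\F_p$-basis of $k$. We call $j$ its \emph{height}. For
a reduced $a=\sum a_\nu u^\nu\in R_\lambda$ put
\[ \xi_\iota(a)=\sum_{\substack{pj<\nu\le p(j+1)\\ \nu\equiv i\bmod p\Z_{(p)}}}
\Tr(c\,\theta_r\,a_\nu). \]
This does not depend on the level, because the $\theta_r$ are compatible. In the sum, $e\nu$ meets
each class modulo $e$ once. If $a$ is killed by all $T_\lambda$-translates of the $\xi_\iota$ with
given $j$ and $i$, the normality of $\theta_r$ gives $\sum_\nu\zeta^{e\nu}a_\nu=0$ for all $e$-th
roots of unity $\zeta$, so these $a_\nu$ vanish. Counting dimensions, the translates of the
$\xi_\iota$ of height $j$ form a basis of the dual of $H_\lambda(j+1)/H_\lambda(j)$.

By linear algebra we choose a $j$-small product $y_\iota^\lambda$ of powers of the $\sigma_{m,c}$
which induces $\xi_\iota$ on $H_\lambda(j+1)$. By \eqref{eq:conj}, the conjugates of the
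$y_\iota^\lambda$ under $T_\lambda$ form an effective good basis.

\subsection{Compatible bases}
The elements $y_\iota^\lambda$ need not be compatible under the projections. We correct them as in
Moore's proof that simplicial groups satisfy the extension condition.

\begin{prop}\label{prop:glue}
There are elements $x_\iota=(x^\lambda_\iota)_\lambda$ of $\Gamma_\infty$ such that, at every level
$\lambda=(e,r)$, the $T_\lambda$-conjugates of the $x_\iota^\lambda$ form a good basis. This basis
is effective, with a running time which is also polynomial in $e$ and $r$.
\end{prop}

\begin{proof}
Fix $\lambda$ and let $\mu=(e',r')\le\lambda$. The $T_\mu$-conjugates of the
$\pi_\mu(y_\iota^\lambda)$ form an effective good basis of $\Gamma_\mu$. In terms of the two bases,
$\pi_\mu$ is the reduction $\Z/e\times\Z/r\to\Z/e'\times\Z/r'$ of the exponents of $\tau$ and
$\varphi$. Take the section of this reduction given by least non-negative residues on each primary
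component. By freeness it defines a homomorphism $s_\mu:\Gamma_\mu\to\Gamma_\lambda$ with
$\pi_\mu s_\mu=1$. The maps $\epsilon_\mu=s_\mu\pi_\mu$ truncate digits on each primary component,
so
\[ \epsilon_\mu\epsilon_{\mu'}=\epsilon_{\mu\wedge\mu'}. \]
If $A$ is $w$-bounded, Lemma \ref{lem:free} computes a matrix $A_\mu$ of level $\mu$ such that
$\rho_A\circ s_\mu=\rho_{A_\mu}$, and $A_\mu$ is $w$-bounded \emph{with the same $w$}. In particular
$s_\mu$ preserves $j$-smallness, and it pulls $H_\lambda(j+1)$ back into $H_\mu(j+1)$.

Fix an index of height $j$ and drop it from the notation. Suppose that compatible elements $x^\mu$
are defined for $\mu<\lambda$, that they are $j$-small, and that they induce $\xi$ on $H_\mu(j+1)$.
List these levels as $\mu_1,\dots,\mu_l$, and put
\[ \gamma_0=y^\lambda,\qquad
\gamma_i=\gamma_{i-1}\,s_{\mu_i}\bigl(\pi_{\mu_i}(\gamma_{i-1})^{-1}x^{\mu_i}\bigr),\qquad
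x^\lambda=\gamma_l. \]
Then $\pi_{\mu_i}(\gamma_i)=x^{\mu_i}$. For $i'<i$ the $i$-th correcting factor is, by induction,
trivial at level $\mu_{i'}\wedge\mu_i$. It is fixed by $\epsilon_{\mu_i}$, so it is killed by
$\epsilon_{\mu_{i'}}$, and the earlier equalities are preserved. The correcting factors are
$j$-small and kill $H_\lambda(j+1)$. Hence $x^\lambda$ has all the properties assumed for the
$x^\mu$, and we get good bases.

For every $\mu\le\lambda$ we have
\[ \epsilon_\mu(\gamma_i)=\epsilon_\mu(\gamma_{i-1})\;\epsilon_{\mu\wedge\mu_i}(\gamma_{i-1})^{-1}\;
s_{\mu\wedge\mu_i}(x^{\mu\wedge\mu_i}),\qquad\epsilon_\mu(\gamma_0)=y^\lambda. \]
So all the values $\rho_A(\epsilon_\mu\gamma_i)$ can be tabulated once the
$\rho_{A_\mu}(x^\mu)$ are known for $\mu<\lambda$. This takes one recursive call for each such
$\mu$, treating together all indices of height $<hw$. The values at the other indices are $1$. The
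total number $c(e,r)$ of calls is at most $(er)^3$. Indeed $c(1,1)=1$, and for $er\ge2$ induction
gives
\[ c(e,r)\le1+(er)^3\sum_{(a,b)\ne(1,1)}(ab)^{-3}\le1+\tfrac12(er)^3. \]
Every call receives a $w$-bounded matrix of the original dimension, so it costs polynomial time.
\end{proof}

\subsection{From equations to permutations and back}
We call \emph{tuple} on $n$ points a family of permutations $(g_\tau,g_\varphi,(g_\iota)_\iota)$
with the following properties. Almost all $g_\iota$ are trivial, $g_\tau$ has order prime to $p$,
$g_\varphi g_\tau g_\varphi^{-1}=g_\tau^q$, and the normal closure of the $g_\iota$ in the group
generated by the family is a $p$-group. The size of a tuple is measured by $n$ and by the largest
height of a non-trivial $g_\iota$.

\begin{theo}\label{th:dict}
Let $K=k((t))$. Evaluation at $\tau$, $\varphi$ and the $x_\iota$ is a bijection from the continuous
actions of $G_K$ on $n$ points to the tuples on $n$ points. Furthermore:
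\begin{enumerate}
\item[(a)] given a separable polynomial $f$, we can compute in polynomial time the tuple of the
action on its roots, for some numbering of the roots;
\item[(b)] given a tuple, we can compute in polynomial time one irreducible polynomial for each
orbit, whose set of roots is isomorphic to that orbit as a $G_K$-set.
\end{enumerate}
\end{theo}

\begin{proof}
The elements $\tau,\varphi,x_\iota$ generate $G_K$ topologically, and their images under an action
form a tuple. Conversely, given a tuple, let $e$ and $r$ be the orders of $g_\tau$ and $g_\varphi$.
Then $\lambda=(e,r)$ is a level, and $T_\lambda$ acts on the points. By freeness,
$x^\lambda_\iota\mapsto g_\iota$ extends to a $T_\lambda$-equivariant homomorphism on
$\Gamma_\lambda$, which gives the action. If the action is transitive then $e\le n^4$ and
$r\le n^5$, by \eqref{eq:tame} and because a permutation of $p$-power order has order at most $n$.

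(a) We factor $f$ and treat each factor separately, so let $f$ be irreducible and $L=K[X]/(f)$. We
apply Lemma \ref{lem:tri} over the fields $K_\lambda$, by increasing $er$, until it succeeds. By
the bounds just obtained this happens at a level of polynomial size. Enlarging $r$ as in (F2), we
get a basis $b$ of $L\otimes K_\lambda$ with $F(b)=bA$, where $A\in U(R_\lambda)$ and $A(0)=1$.

Then $\varepsilon=bY_A$ is a basis of the fixed vectors of $F$ in $L\otimes K^{\rm sep}$, which form
the algebra of $\F_p$-valued functions on the roots. In this basis $x_\iota$ acts by
$\rho_A(x^\lambda_\iota)$, which Proposition \ref{prop:glue} computes. For $\delta\in\{\tau,\varphi\}$
write $\delta(b)=bC$ and $\delta(\varepsilon)=\varepsilon C_0$. The entries of
$C=Y_AC_0\,\delta(Y_A)^{-1}$ lie in $K_\lambda\cap\Omega_\lambda=k_r(z)$ and are integral over
$R_\lambda$, so they lie in $R_\lambda$. Putting $z=0$, we see that $C_0$ is the constant term of
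the known matrix $C$. In the same way, the structure constants of the algebra in the basis
$\varepsilon$ are the constant terms of those in the basis $b$. We compute the $n$ primitive
idempotents and read off the permutations.

(b) Assume that the tuple is transitive on a set $\Sigma$, and take $\lambda$ as at the beginning of
the proof. Choose a basis $\varepsilon$ of $\F_p^\Sigma$ in which the image of $\Gamma_\lambda$ is
unitriangular. Let $w$ exceed the heights of the non-trivial $g_\iota$. Lemma \ref{lem:free} and
Proposition \ref{prop:glue} give a $w$-bounded $A$ such that $\Gamma_\lambda$ acts by $\rho_A$. Then
$b=\varepsilon Y_A^{-1}$ is a $k_r(z)$-basis of the $\Gamma_\lambda$-equivariant functions
$\Sigma\to\Omega_\lambda$. Multiply its members by the products $cz^a$, with $c$ in a basis of
$k_r/k$ and $0\le a<e$, and sum over $T_\lambda$. The resulting functions $\beta_1,\dots,\beta_l$
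span the $G_K$-equivariant functions over $k(u)$, so they separate the points of $\Sigma$.

Consequently $\beta=\sum_iy^i\beta_i$ is injective for all but at most $ln^2$ values $y\in k[u]$.
The values of $\beta$ are integral over $k[u]$. Their poles at infinity have polynomially bounded
order, by the proof of Lemma \ref{lem:weight}. So $\prod_{a\in\Sigma}(X-\beta(a))$ has coefficients
in $k[u]$ of polynomially bounded degree, and we obtain them exactly from a truncation of the series
$Y_A$. We try values of $y$ by increasing degree until this polynomial is separable.
\end{proof}

\begin{remark}
If the inertia group is transitive, the extension produced in (b) is totally ramified. It can then
be given by an Eisenstein polynomial, and brought to the normal form of \cite{Mon11}.
\end{remark}

\section{Computation of the ramification filtration}

In this section $G$ is the image of a continuous action of $G_K$ on $n\ge2$ points, and $P=G^{0+}$
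is its wild inertia group. The breaks of $G$ lie in $|G|^{-1}\Z$. Fewer than $n$ of them are
positive, since $|P|<p^n$.

\subsection{Generators of large height and base change}
The first lemma concerns a quotient of $P$ for which no small faithful representation is available.
This does no harm, because our bounds depend only on the length of $U$.

\begin{lemma}\label{lem:tail}
Let $v\ge0$. If $\iota$ has height at least $pn^3(v+2)$, then $g_\iota\in G^{v+}$. Conversely, if
$g_\iota=1$ for all indices of height $\ge w$, where $w\ge1$, then $G$ has no break beyond $pn^2w$.
\end{lemma}

\begin{proof}
The group $P$ embeds in the unitriangular $n\times n$ matrices over $\F_p$. Functions on the latter
group are polynomials of degree $<p$ in each entry. Filter them by degree, giving each entry its
depth as degree. Translations act trivially on the graded pieces, and there are at most $pn^3$ of
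these. So the augmentation ideal has vanishing $pn^3$-th power, and the same is true for every
subquotient of the group. Thus the regular representation of $P/G^{v+}$ takes values in some $U$ of
length $h\le pn^3$.

Choose a level $\lambda=(e,r)$, of any size, such that $G_{K_\lambda}$ has image $P$. The resulting
representation of $G_{K_\lambda}$ has no break beyond $e\lceil v\rceil$. By Lemma
\ref{lem:weight}(b), Lemma \ref{lem:red} and (F2), after enlarging $r$ it is conjugate to $\rho_A$
for a $(\lceil v\rceil+1)$-bounded $A$. It kills $x_\iota$, by smallness with $d=h-1$.

The converse follows from Lemma \ref{lem:free}, and from Lemma \ref{lem:weight}(a) over
$K_\lambda$, applied to the permutation module.
\end{proof}

\begin{lemma}\label{lem:den}
Consider a finite action of $G_K$ all of whose orbits have at most $n$ points. Every positive break
of its image is at least $n^{-4}$, and the part of its denominator prime to $p$ is at most $n^4$.
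\end{lemma}

\begin{proof}
Write $G_i$ for the lower ramification groups of the image, and put $e=|G_0/G_1|$. Let $i>0$ be a
lower break. Then $\tau$ acts on $G_i/G_{i+1}\subset\bar k$ as multiplication by a root of unity of
order $e_i=e/\gcd(e,i)$ \cite[IV, \S2, Prop.~9]{Ser79}. It acts freely on the non-zero elements, so
$e$ divides $i(|G_i|-|G_{i+1}|)$. Every chief factor of the image is a chief factor of its
restriction to some orbit, so $e_i\le n^4$ by \eqref{eq:tame}. The corresponding upper break $v$
satisfies
\[ e|G_1|\,v=i|G_i|+\sum_{j=1}^{i-1}j\,(|G_j|-|G_{j+1}|)\equiv i|G_i|\pmod e. \]
Hence the part of the denominator of $v$ prime to $p$ is $e_i$. The first positive break equals
$i/e\ge1/e_i$.
\end{proof}

The next lemma is a form of arithmetic disjointness \cite{Mau67}. It holds in both characteristics.

\begin{lemma}\label{lem:disj}
Let $K'/K$ be separable and totally ramified of $p$-power degree, and assume that none of its
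breaks is a break of $G$. Then $G_{K'}$ maps onto $G$, and $G_{K'}^{\psi_{K'/K}(v)}$ maps onto $G^v$
for every $v\ge0$.
\end{lemma}

\begin{proof}
Let $M$ be the kernel of $G_K\to G$. We claim that $G_K^v\cap M$ and $G_K^v$ have the same orbits on
the embeddings of $K'$. This is clear for large $v$. As $v$ decreases, the orbits of $G_K^v$ change
only at a break $b$ of $K'/K$. There $G_K^b=(G_K^b\cap M)\,G_K^{b+\varepsilon}$ by hypothesis, so
the claim propagates. It gives $G_K^v=(G_K^v\cap M)(G_K^v\cap G_{K'})$. For $v=0$ it shows that $M$
is transitive, so $G_K=MG_{K'}$.
\end{proof}

Let $Q$ be the least power of $p$ with $Q-1>n^4$. Given $v\ge n^{-4}$, let $a\equiv1\bmod p(Q-1)$ be
the largest integer such that $b=a/(Q-1)\le v$. Define $K'=k((t'))$ by
\begin{equation}\label{eq:zoom}
t=t'^{\,Q}+t'^{\,Q+a}.
\end{equation}
The conjugates $t'(1+y)$ of $t'$ satisfy $y^Q+t'^a((1+y)^{Q+a}-1)=0$. Since $p\nmid a$, the Newton
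polygon shows that $b$ is the only break of $K'/K$. Thus
$\psi_{K'/K}(x)=\max\{x,\,b+Q(x-b)\}$. As $0\le v-b<p$, we obtain
\begin{equation}\label{eq:stretch}
\psi_{K'/K}(v)<v+pQ,\qquad\psi_{K'/K}(v+\varepsilon)=\psi_{K'/K}(v)+Q\varepsilon
\quad(\varepsilon\ge0).
\end{equation}
The denominator of $b$ is $Q-1$. By Lemma \ref{lem:den}, Lemma \ref{lem:disj} therefore applies to
$K'$ and to every action whose orbits have at most $n$ points.

\subsection{Stretching and truncating}
Theorem \ref{th:dict} determines an action only up to a renumbering of the points. To carry a normal
subgroup $N$ through a base change, we encode it by two actions which agree exactly modulo $N$.

A \emph{state} consists of an action $\rho$ of $G_K$ on $n$ points, given by its tuple, a chain of
permutation groups $N_1\subset\dots\subset N_s$ with $s\le n$, and a composition $\Psi$ of Herbrand
functions of extensions \eqref{eq:zoom}. We require the following after some renumbering of the
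points, which we need not know. The image of $\rho$ is $G$, the $N_i$ are normal in $G$ and
contained in $P$, and
\begin{equation}\label{eq:state}
\rho\bigl(G_K^{\Psi(x)}\bigr)\,N_s=G^xN_s\qquad\text{for all }x\ge0.
\end{equation}
Here $G^x$ always refers to the original action, which is itself a state with $s=1$, $N_1=1$ and
$\Psi(x)=x$.

\begin{algo}[One round at $v\ge n^{-4}$]\label{alg:round}\
\begin{enumerate}
\item Put $J=\lceil pn^3(\Psi(v)+2)\rceil$. Replace $N_s$ by the normal closure of $N_s$ and of the
$g_\iota$ of height $\ge J$.
\item Define a tuple $\rho_0$ as follows. Keep $g_\tau$, $g_\varphi$ and the $g_\iota$ of height
$<J$. Take one index of each height $J,\dots,J+sn-1$, divide these indices into $s$ sets of $n$, and
assign generators of $N_i$ to the $i$-th set. Set all other $g_\iota$ to $1$. For $1\le i\le s$ let
$\rho_i$ be $\rho_0$ with the values on the $i$-th set replaced by $1$.
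\item Construct polynomials for $\rho_0,\dots,\rho_s$ by Theorem \ref{th:dict}(b). Make the
substitution \eqref{eq:zoom} attached to $\Psi(v)$, and rename $t'$ as $t$. Compute the tuples
$\rho'_0,\dots,\rho'_s$ of the new polynomials by Theorem \ref{th:dict}(a).
\item Return the action $\rho_0'$, the groups $\rho'_0(\ker\rho'_i)$, and the function
$\psi_{K'/K}\circ\Psi$.
\end{enumerate}
\end{algo}

\begin{prop}\label{prop:round}
A round turns a state into a state. Up to renumbering, it leaves $N_1,\dots,N_{s-1}$ unchanged and
replaces $N_s$ by a group $N'_s$ such that
\[ N_s\subset N_s'\subset N_sG^{v+},\qquad G^x\subset N'_s\ \text{ whenever }\ \Psi(x)>pn^2(J+n^2), \]
where $\Psi$ is the function before the round. The size of the returned tuple is polynomial in $n$,
$p$, $\log q$ and $\Psi(v)$, independently of the size of the input tuple.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tail} and \eqref{eq:state}, the elements adjoined in step (1) lie in $N_sG^{v+}$.
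The families of step (2) are tuples, because all their $g_\iota$ lie in $P$. The action $\rho_0$
agrees with $\rho$ modulo $N'_s$, and its image contains $N_s'$. So its image is $G$, and it
satisfies \eqref{eq:state} with $N'_s$. By Lemma \ref{lem:tail} it has no break beyond
$pn^2(J+n^2)$, which proves the assertion about $G^x$.

The actions $\rho_0$ and $\rho_i$ agree modulo $N_i$, where $N_s$ now stands for $N'_s$. Hence
$\rho_0(\ker\rho_i)\subset N_i$, and the generators in the $i$-th set show that equality holds. By
Lemma \ref{lem:disj}, the base change preserves the joint image of $\rho_0,\dots,\rho_s$ and
reindexes its filtration by $\psi_{K'/K}$. So step (4) recovers the same subgroups, and
\eqref{eq:state} holds for the new function. These subgroups are computed from pointwise
stabilizers in the joint image. Finally, steps (3) and (4) only receive tuples of height less than
$J+n^2$.
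\end{proof}

\begin{theo}\label{th:charp}
Let $K=k((t))$. From the tuple of an action we can compute in polynomial time the breaks of its
image $G$, and generators of $G$ and of all the $G^v$ with respect to one numbering of the points.
\end{theo}

\begin{proof}
Put $\varepsilon=1/|G|\ge1/n!$, and let $v\in\varepsilon\Z$ with $v\ge n^{-4}$, so that
$G^{v+}=G^{v+\varepsilon}$. Start from a state with $N_s\subset G^{v+}$, and repeat Algorithm
\ref{alg:round} at $v$. By \eqref{eq:stretch}, each round increases $\Psi(v)$ by less than $pQ$. It
also multiplies $\Psi(v+\varepsilon)-\Psi(v)$, which is initially at least $\varepsilon$, by $Q$. So
the threshold in Proposition \ref{prop:round} grows linearly with the number of rounds, while
$\Psi(v+\varepsilon)$ grows exponentially. After polynomially many rounds $\Psi(v+\varepsilon)$
exceeds the threshold, and one more round gives $N_s=G^{v+}$. By the last assertion of the
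Proposition, all the tuples which occur have size polynomial in the input and in the initial value
of $\Psi(v)$.

Starting from the original action we can thus compute $|G^{v+}|$. For $0\le v<n^{-4}$ this order is
$|P|$, by Lemma \ref{lem:den}. The breaks lie in $\varepsilon\Z$, and they are polynomially bounded
by Lemma \ref{lem:tail}. Bisection therefore finds all the positive breaks $v_1>\dots>v_l$ with
polynomially many such computations.

Start again from the original action. For $i=1,\dots,l$ in turn, perform rounds at $v_i$ until the
last group $N_i$ of the chain is $G^{v_i+}$, and then append $N_{i+1}=N_i$. The values $\Psi(v_i)$
remain polynomially bounded, because $\Psi(v_{i+1})\le\Psi(v_i)$. The final state contains $G$ and
all the $G^{v_i+}$ in a common numbering. By \eqref{eq:state}, $P$ is the normal closure of the last
group of the chain and of the $g_\iota$, and $G^0=\langle P,g_\tau\rangle$.
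\end{proof}

\subsection{Fields of characteristic zero}\label{sec:padic}
We use the following theorem of Deligne \cite[Th\'eor\`eme 2.8 and \S3.5]{Del84}. Let $E$ be a
$p$-adic field with residue field $k$ and uniformizer $\varpi$, and put $r=v_E(p)$. The isomorphism
$\cO_E/\varpi^r\cong k[t]/t^r$ sending $\varpi$ to $t$ induces an isomorphism
\[ G_E/G_E^r\cong G_{k((t))}/G_{k((t))}^r \]
which preserves the upper numbering. Consider an extension of $E$ on whose embeddings $G_E^r$ acts
trivially, given by an unramified extension and an Eisenstein polynomial $X^d+\varpi\sum a_iX^i$ over
it. The corresponding extension of $k((t))$ is given by the same residue field and by
$X^d+t\sum a'_iX^i$, where $a_i'\bmod t^r$ corresponds to $a_i\bmod\varpi^r$.

Let $f$ have Galois group $G$ over a $p$-adic field $K$ with uniformizer $\pi$. We need a base
change of polynomial degree which makes this theorem applicable and loses no ramification group. Let
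$\ell$ be the least prime larger than $n$ and $p$, and let $p^m\le n<p^{m+1}$. Define a tower
$K\subset K_0\subset K_1\subset K_2$ by adjoining $\pi_0,\pi_1,\pi_2$, where
\[ \pi_0^\ell=\pi,\qquad\pi_1^p+\pi_0\pi_1+\pi_0=0,\qquad\pi_2^{p^{m+1}}=\pi_1 . \]
Since $\ell\nmid|G|$, the passage to $K_0$ preserves $G$ and its ramification groups. It multiplies
the positive breaks by $\ell$, so they now lie in $\ell\Z_{(\ell)}$.

The extension $K_1/K_0$ has the single break $b=1/(p-1)$. Put $e_1=v_{K_1}(p)$, which is a multiple
of $\ell$. From the valuations of $\zeta-1$ for $p$-power roots of unity $\zeta$, the extension
$K_2/K_1$ has lower breaks $e_1p^jb$ and upper breaks $e_1(j+b)$, for $1\le j\le m+1$. So the breaks
of $K_2/K_0$ are $b$ and
\[ b+\frac{e_1(j+b)-b}{p}\equiv\frac1p\pmod{\ell\Z_{(\ell)}}. \]
None of them lies in $\ell\Z_{(\ell)}$. By Lemma \ref{lem:disj}, the Galois group of $f$ over $K_2$
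is $G$, with its filtration reindexed by the known function $\psi_{K_2/K}$.

An extension of $K_1$ of degree at most $n$ has no break beyond $e_1(m+b)$. This follows from the
standard bounds on the different and on the last lower break, see \cite[Lemma 2]{Mon11}. Over $K_2$
the breaks of $G$ are therefore at most $e_1p^mb$, which is less than $v_{K_2}(p)=e_1p^{m+1}$.

We factor $f$ over $K_2$ and transfer each factor to $k((t))$ by Deligne's theorem. The new
extensions have the same ramification, so generators of their rings of integers have minimal
polynomials of polynomial size. We apply Theorem \ref{th:dict}(a) to each of them, and Theorem
\ref{th:charp} to the union of the actions. Then we undo the reindexing. Together with the case of
characteristic $p$, this proves our main result.

\begin{theo}\label{th:main}
There is a deterministic algorithm which, given a non-archimedean local field $K$ with finite
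residue field and a separable polynomial $f$ of degree $n$ over $K$, computes the exact upper
ramification breaks of the splitting field of $f$. It also computes generators of the Galois group
$G\subset S_n$ and of every ramification group $G^v$, with respect to one numbering of the roots.
Its running time is polynomial in $p$, $\log q$ and the size of $f$.
\end{theo}

\begin{remark}
The orders $|G^v|$ give the Herbrand function of the splitting field, hence the lower numbering.
They also give the valuation of its different,
\[ v_K(\mathfrak D)=1-\frac1{|G^0|}+\int_0^\infty\Bigl(1-\frac1{|G^v|}\Bigr)\,dv . \]
Let $f\in\Z[X]$ be monic and separable. For $K=\Q_p$ this number is the exponent of $p$ in the root
discriminant of the splitting field of $f$ over $\Q$. Only primes $p\le n$ can ramify wildly. So
the contribution of all wild primes to that root discriminant is computable in time polynomial in
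the bit size of $f$, without knowing the Galois group over $\Q$.
\end{remark}

\begin{remark}
We have not tried to optimize the exponents, which are large. Theorem \ref{th:dict} is proved only
in characteristic $p$. It would be interesting to have a similar two-way correspondence for a
presentation of the absolute Galois group of a $p$-adic field.
\end{remark}

\end{document}
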